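\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\Av}{\mathbf E}

\begin{document}

\title[The second moment of $3$--torsion in characteristic $3$]
{The second moment of $3$--torsion in class groups\\ of quadratic function fields of characteristic $3$\\ and applications}
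\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be any power of $3$. We order the quadratic extensions $K$ of $\F_q(t)$ by discriminant and write $\OO_K$ for the integral closure of $\F_q[t]$ in $K$. We prove that the mean of $|\Cl(\OO_K)[3]|^2$ is $6$ for imaginary fields and $22/9$ for real fields, which are the values predicted by Cohen and Lenstra. The same holds under finitely many local conditions. The proof describes $3$--torsion classes by differentials fixed by the Cartier operator. A pair of such differentials imposes two linear equations on the three Frobenius coordinates of the discriminant, and we show that the solutions of these equations are equidistributed. As an application, a positive proportion of quadratic function fields of characteristic $3$ have class number divisible by $3$. The lower density is at least $7/16=0.4375$ in the imaginary case and $23/144=0.1597\ldots$ in the real case. The conjectured densities are $0.4398\ldots$ and $0.1598\ldots$.
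\end{abstract}

\maketitle

\section{\bf Introduction}

This paper concerns the Cohen--Lenstra conjectures for quadratic extensions of $\F_q(t)$ at the prime equal to the characteristic, when that prime is $3$. We have two goals.

{\it First,} we compute the second moment. Let $f\in\F_q[t]$ run through the squarefree polynomials of degree $n$ with a given leading coefficient, and let $\Cl(f)$ be the class group of $\F_q[t,\sqrt f]$. We call $f$ {\it real} if $\infty$ splits in $\F_q(t,\sqrt f)$, and {\it imaginary} otherwise. For every fixed power $q$ of $3$, including $q=3$, we prove that
$$\lim_{n\to\infty}\ \Av_f\,|\Cl(f)[3]|^2=
\begin{cases}6&\text{in the imaginary case,}\\ 22/9&\text{in the real case,}\end{cases}$$
where $\Av$ denotes an average (see Theorem \ref{moments}). The corresponding first moments are $2$ and $4/3$.

{\it Second,} we answer, in characteristic $3$, the question whether a positive proportion of quadratic fields have class number divisible by $3$. The proportion is asymptotically at least $7/16$ for imaginary fields and at least $23/144$ for real fields (see Theorem \ref{divisibility}). These bounds are within $0.003$ and $0.0001$, respectively, of the conjectured densities. A first moment cannot give such a result, since it might be carried by a set of density zero.

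\medskip

The conjectures are due to Cohen and Lenstra \cite{CL}, and were carried over to function fields by Friedman and Washington \cite{FW}; see \cite{El} for a recent survey. The first moment of $3$--torsion is the theorem of Davenport and Heilbronn \cite{DH}, extended to global fields in \cite{DW} and \cite{BSW}. We include a proof in our setting, but claim no novelty for it. Higher moments over $\F_q(t)$ were studied by Ellenberg, Venkatesh and Westerland \cite{EVW}. Landesman and Levy \cite{LL} determined the moment attached to a finite abelian group $H$ of odd order, provided that $|H|$ is prime to $q$ and $q$ is large in terms of $H$. Those methods rely on tame Hurwitz spaces and do not apply at the characteristic. Over $\mathbb Q$, an upper bound for the second moment of $3$--torsion has been announced by Pagano, as reported in \cite[Remark 7.1]{TK}.

At the characteristic, the random Dieudonn\'e modules of Cais, Ellenberg and Zureick-Brown \cite{CEZB} again lead to the Cohen--Lenstra law. However, the $a$--numbers of hyperelliptic curves in characteristic $3$ do not follow that model; see \cite{CEZB} and the work of Garton, Thunder and Weir \cite{GTW}, which is the closest to ours in method. To our knowledge, neither a second moment nor a positive proportion of class numbers divisible by $p$ was known for the quadratic extensions of $\F_q(t)$ in any odd characteristic $p$.

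\medskip

The proof has three parts. In \S2 we identify $3$--torsion classes with polynomials $u$ satisfying $\CC(uf)=u$, where $\CC$ is the Cartier operator. This uses the description of $p$--torsion by logarithmic differentials, in the form with prescribed poles given by Greither and Popescu \cite[\S6]{GP}. As in \cite{GTW}, we use that $\CC(uf)$ is linear in the three Frobenius coordinates of $f$. Here the equation is inhomogeneous, and we solve it for $f$ with $u$ fixed. In \S3 we bound the contribution of the pairs $(u_1,u_2)$ for which the resulting $2\times3$ system degenerates. In \S4 we treat the remaining pairs. Each has only boundedly many solutions $f$, so equidistribution of these solutions in residue classes requires cancellation in an exponential sum. We obtain it by a shifting argument in the spirit of the $q$--analogue of van der Corput's method \cite{HB}. The main theorems are deduced in \S5.

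We do not prove the full Cohen--Lenstra law, nor that the densities above exist. With three or more differentials the linear system has no free variable left, and our method gives no higher moment.

\section{\bf Logarithmic differentials and the $3$--torsion of class groups}

Throughout, $q$ is a fixed power of $3$, and implied constants may depend on $q$. For a place $P$ of $\F_q(t)$, let $O_P$ be the completed local ring, with Haar measure of mass $1$. For a divisor $D$, put $|D|=q^{\deg D}$. Polynomials of degree at most $a$ are viewed as sections of $\OO(a)$ on $\PP^1$; at $\infty$ they become elements of $O_\infty$ after multiplication by $t^{-a}$. A random section of $\OO(a)$ is uniformly distributed modulo any effective divisor of degree at most $a+1$.

Put $\tau=t$ at finite places and $\tau=1/t$ at $\infty$. Every $x\in O_P$ is uniquely of the form $x_0^3+x_1^3\tau+x_2^3\tau^2$, and we set $\CC(x)=x_2$. Thus the Cartier operator sends $x\,d\tau$ to $\CC(x)\,d\tau$. On polynomials, $\CC$ is taken with $\tau=t$.

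\begin{definition}
Let $V_g$ and $W_g$ be the spaces of polynomials of degree at most $2g+2$ and $g-1$, respectively. For $f\in V_g$, put
$$\Lambda_g(f):=\{u\in W_g\mid \CC(uf)=u\}.$$
This is an $\F_3$--vector space. Let $r_k(f)$ be the number of $\F_3$--linearly independent ordered $k$--tuples in it.
\end{definition}

Note that
\begin{equation}\label{rk}
|\Lambda_g(f)|=1+r_1(f),\qquad |\Lambda_g(f)|^2=1+4r_1(f)+r_2(f).
\end{equation}

\begin{proposition}\label{classgroup}
Let $f$ be squarefree and $g\geq1$.
\begin{enumerate}
\item If $\deg f\in\{2g,2g+1\}$, then $|\Lambda_g(f)|=\delta\cdot|\Cl(f)[3]|$, where $\delta=3$ if $f$ is real and $\delta=1$ otherwise.
\item If $\deg f\in\{2g+1,2g+2\}$, then $\Lambda_g(f)\simeq J(\F_q)[3]$, where $J$ is the Jacobian of $y^2=f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K=\F_q(t,y)$, with $y^2=f$. By Cartier's theorem \cite[Theorem 9.2.2]{GS}, the map $x\mapsto dx/x$ identifies $K^\times/K^{\times3}$ with the differentials fixed by the Cartier operator. The form $dx/x$ has at most simple poles, and is regular at $v$ if and only if $3\mid\ord_vx$. Hence the fixed differentials which are regular at all finite places form an extension of $\Cl(f)[3]$ by $\OO_K^\times/\OO_K^{\times3}$, a group of order $\delta$. Likewise, the everywhere regular ones form a group isomorphic to $J(\F_q)[3]$. (Compare \cite{Se} and \cite[\S6]{GP}.)

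A differential which is regular at the finite places has the form $v\,dt+u\,dt/y$, with $u,v\in\F_q[t]$. In case (1) it has at most simple poles at infinity if and only if $v=0$ and $u\in W_g$. In case (2) the same conditions are equivalent to regularity. Finally, $u\,dt/y=uf\,dt/y^3$ is sent to $\CC(uf)\,dt/y$ by the Cartier operator.
\end{proof}

From now on $k\in\{1,2\}$, and elements $U\in W_g^k$ are column vectors. An exponent $(3)$ means that each entry is cubed. Write
$$U=X_0^{(3)}+tX_1^{(3)}+t^2X_2^{(3)},\qquad f=f_0^3t^2+f_1^3t+f_2^3 .$$
This gives additive bijections $W_g^k\simeq\bigoplus_iH^0(\OO(a_i))^k$ and $V_g\simeq H^0(\mathcal E)$, where
$$a_i=\Big\lfloor\frac{g-1-i}3\Big\rfloor,\qquad e_i=\Big\lfloor\frac{2g+i}3\Big\rfloor,\qquad \mathcal E=\bigoplus_{i=0}^2\OO(e_i).$$
We have $a_i+e_i=g-1$, $\sum e_i=2g$ and $a_2+1\geq a_0\geq a_1\geq a_2=\lfloor g/3\rfloor-1$. In these coordinates,
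\begin{equation}\label{phi}
\CC(Uf)=\varphi_U(f):=f_0X_0+f_1X_1+f_2X_2 .
\end{equation}
We view $\varphi_U$ as a morphism of sheaves $\mathcal E\to\OO(g-1)^k$, with matrix $X=(X_0,X_1,X_2)$. We say that $U$ is {\it solvable} if $\varphi_U(f)=U$ for some $f\in V_g$.

\begin{remark}\label{local}\rm
The same formulas, with $\tau$ in place of $t$, define $X$ and $\varphi_U:O_P^3\to O_P^k$ for any $U\in O_P^k$. At $\infty$, the local coordinates of a global $U$ and $f$ are the sections $X_i$ and $f_i$, up to one and the same permutation of the indices. Indeed, the relevant exponents of $\tau$ are the residues of $g-1-i$ and $2g+i$ modulo $3$, which add up to $2$. So the equation $\varphi_U(f)=U$ has the same local form at all places. Prescribing $f$ modulo $P^3$ amounts to prescribing $(f_0,f_1,f_2)$ modulo $P$.
\end{remark}

\begin{definition}
Let $c_P(U)\leq\infty$ be the least valuation at $P$ of a $k\times k$ minor of $X$. If $X$ has rank $k$, we say that $U$ has {\rm full rank} and put $D(U):=\sum_Pc_P(U)P$.
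\end{definition}

The local cokernel of $\varphi_U$ has order $|P|^{c_P(U)}$.

\begin{lemma}\label{kernel}
\begin{enumerate}
\item A solvable $U$ has full rank if and only if its entries are $\F_3$--linearly independent.
\item Let $U$ have full rank, let $M$ be an effective divisor of degree $m$, and let $\KK$ be the kernel of $\varphi_U$ on $\mathcal E(-M)$. Then
$$\chi(\KK)=(2-k)g+3+(k-3)m+\deg D(U).$$
Moreover, $H^1(\KK)=0$ if $M=0$, and also if $k=1$ and $g\geq3m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The only point to check is that, for $k=2$, a solvable $U$ with $u_1\neq0$ and proportional rows has dependent entries. In that case $u_2=r^3u_1$ for some $r\in\F_q(t)$. Then $u_2=\CC(u_2f)=ru_1$, so $r^3=r$ and $r\in\F_3$.

(2) The image of $\mathcal E(-M)$ has colength $\deg D(U)$ in $\OO(g-1)(-M)^k$, which gives $\chi(\KK)$. If $k=2$ and $M=0$, then $\KK$ is a line bundle of degree at least $2$. If $k=1$, then $\KK$ is a sum of two line bundles of total degree at least $g+1-2m$, each of degree at most $e_2-m$. So each has degree at least $(g+1)/3-m$.
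\end{proof}

In particular, for $U$ of full rank,
\begin{equation}\label{trivial}
\#\{f\in V_g\mid\varphi_U(f)=U\}\leq q^{(2-k)g+3}\,|D(U)| .
\end{equation}

\section{\bf Degenerate systems and uniform bounds}

Summing \eqref{trivial} over all $U$ is not good enough when $k=2$. One has to use that a degenerate system is rarely solvable. We do this locally for small $D(U)$, and by means of the Hurwitz formula for large $D(U)$.

\begin{lemma}\label{probabilities}
Let $U\in O_P^k$ be Haar random.
\begin{enumerate}
\item The probability that $c_P(U)\geq c$ is at most $3|P|^{-2c}$.
\item Let $k=2$. The probability that some nonzero row vector $\lambda$ over the residue field satisfies $\lambda X\equiv0$ and $\lambda U\equiv0\pmod P$ is at most $6|P|^{-3}$.
\end{enumerate}
These events depend only on $X$ modulo $P^c$ and modulo $P$, respectively.
\end{lemma}

\begin{proof}
(1) For $k=1$ the probability is $|P|^{-3c}$. For $k=2$, suppose that $X$ has elementary divisors $P^\alpha,P^\beta$, with $\alpha\leq\beta$. Then $X$ is divisible by $P^\alpha$, and the quotient is killed modulo $P^{\beta-\alpha}$ by one of at most $2|P|^{\beta-\alpha}$ classes of primitive rows. This has probability at most $2|P|^{-6\alpha-2(\beta-\alpha)}$. Now sum over $\alpha+\beta\geq c$.

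(2) The four points $\lambda\in\PP^1(\F_3)$ contribute at most $4|P|^{-3}$. For any other $\lambda$, the rows $\lambda$ and $\lambda^{(3)}$ are independent. Since $\lambda^{(3)}U=\sum_i(\lambda X_i)^3\tau^i\equiv0$, we get $U\equiv0$. This leaves $|P|^2$ of the $|P|^3$ matrices killed by $\lambda$. So these $\lambda$ contribute at most $(|P|+1)|P|^{-4}$.
\end{proof}

Let $U=(u_1,u_2)^T\in W_g^2$ have full rank. Let $G$ be the divisor of common zeros of the sections $u_1,u_2$ of $\OO(g-1)$. Then $\rho=u_1/u_2$ is not a cube, so it is a separable map $\PP^1\to\PP^1$ of degree $n=g-1-\deg G$. Its different $\Ram$ has degree $2n-2$. Denoting ramification indices by $\epsilon_P$, we put
$$B:=\sum_{\rho(P)\in\PP^1(\F_3)}\lfloor\epsilon_P/3\rfloor P,\qquad R:=\min(\Ram,2G).$$
The different exponent is at least $\epsilon_P-1$, and at least $\epsilon_P$ if $3\mid\epsilon_P$. Hence $3B\leq\Ram$.

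\begin{lemma}\label{divisor}
If $U$ as above is solvable, then $3D(U)\leq2G+R+3B$.
\end{lemma}

\begin{proof}
Fix $P$, and let $\gamma,\omega,b$ be its multiplicities in $G,\Ram,B$. The Wronskian $u_1\partial_\tau u_2-u_2\partial_\tau u_1$ has valuation $2\gamma+\omega$. It also equals
$$\det(X_0,X_1)^3+2\tau\det(X_0,X_2)^3+\tau^2\det(X_1,X_2)^3$$
in local coordinates. Therefore
\begin{equation}\label{first}
3c_P(U)\leq2\gamma+\omega.
\end{equation}

Let $P^\alpha,P^\beta$ be the elementary divisors of $X$, with $\alpha\leq\beta$. Clearly $3\alpha\leq\gamma$. We claim that $\beta\leq\gamma+b$, and may assume that $\beta>\gamma$. Choose a row $\lambda$, of the form $(1,\ell)$ or $(\ell,1)$ with $\ell\in O_P$, such that $\lambda X\equiv0\pmod{P^\beta}$. Then $\lambda^{(3)}U\equiv0\pmod{P^{3\beta}}$. By solvability, also $\lambda U\equiv0\pmod{P^\beta}$.

Let $U'$ be the primitive vector obtained by dividing $U$ by the $\gamma$--th power of a uniformizer. Both $\lambda$ and $\lambda^{(3)}$ kill $U'$ modulo $P^{\beta-\gamma}$, so $\ell^3\equiv\ell$ modulo $P^{\beta-\gamma}$. Thus $\lambda$ is congruent modulo $P^{\beta-\gamma}$ to a row $\lambda_0$ with entries in $\F_3$. Cubing gives $\lambda^{(3)}\equiv\lambda_0$ modulo $P^{3(\beta-\gamma)}$, and hence $\lambda_0U'\equiv0$ modulo $P^{3(\beta-\gamma)}$. So $b\geq\beta-\gamma$, as claimed.

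It follows that $3c_P(U)=3\alpha+3\beta\leq4\gamma+3b$. Together with \eqref{first}, this gives $3c_P(U)\leq2\gamma+\min(\omega,2\gamma)+3b$.
\end{proof}

\begin{proposition}\label{tail}
The number of pairs $(f,U)\in V_g\times W_g^k$, with $U$ of full rank and $\varphi_U(f)=U$, is $O(q^{2g})$. The number of those with $\deg D(U)>c$ is at most $(\varepsilon(c)+o(1))q^{2g}$ as $g\to\infty$, where $\varepsilon(c)\to0$ as $c\to\infty$.
\end{proposition}

\begin{proof}
For $k=1$, at most $q^g|D|^{-3}$ nonzero $U$ have $D(U)=D$. Since $\sum_D|D|^{-2}$ converges, the result follows from \eqref{trivial}. For $k=2$, by \eqref{trivial} we have to bound the sum of $|D(U)|$ over the solvable $U$ of full rank.

\medskip
\noindent{\bf Step 1. The range $\deg D(U)\leq g/3$.} Fix $D$ in this range. Then $X$ is uniformly distributed modulo $D$. Suppose that $U$ is solvable and $D(U)=D$. At each place of multiplicity $j\geq2$ in $D$ we have $c_P(U)\geq j$. At each place of multiplicity $1$ the event of Lemma \ref{probabilities}(2) occurs. So the contribution of $D$ is at most $q^{2g}$ times the term indexed by $D$ in the expansion of
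$$\prod_P\Big(1+6|P|^{-2}+3\sum_{j\geq2}|P|^{-j}\Big).$$
This product converges, which gives both assertions in this range.

\medskip
\noindent{\bf Step 2. The range $\deg D(U)>g/3$.} Fix $s=\deg G$ and $b=\deg B$, and put $n=g-1-s$. Lemma \ref{divisor} gives $4s/3+b>g/3$, so $s/3+b>g/12$. Write $U=hU'$, where $h$ is a section of $\OO(s)$ with divisor $G$, and $U'$ is a nowhere vanishing section of $\OO(n)^2$. The divisors $\Ram$ and $B$ depend only on $U'$.

First we count the $U'$. We have $B=\sum_{\lambda\in\PP^1(\F_3)}B_\lambda$, with disjoint supports, where $\lambda U'$ vanishes on $3B_\lambda$. There are $O(g^3q^b)$ choices for the four divisors $B_\lambda$. The vanishing conditions define a subsheaf $\mathcal L\subset\OO(n)^2$ of degree $2n-3b$. If there is at least one corresponding $U'$, it yields an exact sequence
$$0\longrightarrow\OO\longrightarrow\mathcal L\longrightarrow\OO(2n-3b)\longrightarrow0.$$
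Since $3b\leq\deg\Ram=2n-2$, we get $h^0(\mathcal L)=2n-3b+2$. So there are $O(g^3q^{2n-2b})$ possible $U'$.

Next, fix $U'$. By the usual divisor bound, there are $q^{o(g)}$ effective divisors $R\leq\Ram$. For each of them, at most $q^{s+1}|R|^{-1/2}$ nonzero sections $h$ satisfy $2G\geq R$. Lemma \ref{divisor} gives $|D(U)|\leq q^{2s/3+b}|R|^{1/3}$. Hence the sum of $|D(U)|$ over the $h$ for which $U$ is solvable is at most $q^{5s/3+b+o(g)}$.

The total for given $s$ and $b$ is thus at most $q^{2g-s/3-b+o(g)}$. Summing over the $O(g^2)$ pairs $(s,b)$, we obtain at most $q^{2g-g/12+o(g)}$.
\end{proof}

\begin{corollary}\label{squares}
The sum of $|\Lambda_g(f)|^2$ over the nonzero $f\in V_g$ divisible by the square of a prime polynomial of degree greater than $z$ is $O(q^{2g-z})$.
\end{corollary}

\begin{proof}
By \eqref{rk}, Lemma \ref{kernel}(1) and Proposition \ref{tail}, we have $\sum_{f\in V_h}|\Lambda_h(f)|^2=O(q^{2h})$ for all $h\geq-1$. Let $f=P^2\tilde f$ and $d=\deg P$. The kernel of reduction modulo $P$ on $\Lambda_g(f)$ is $P\cdot\Lambda_{g-d}(\tilde f)$, because $\CC(P^3u\tilde f)=P\,\CC(u\tilde f)$. Expanding at a root of $P$ shows that each $u\in\Lambda_g(f)$ satisfies $u^3\equiv u\tilde f\,(P')^2\pmod P$. This congruence has at most three solutions. Therefore $|\Lambda_g(f)|\leq3|\Lambda_{g-d}(\tilde f)|$, and it remains to sum $q^{2g}|P|^{-2}$ over $\deg P>z$.
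\end{proof}

The next lemma is an instance of Poonen's closed point sieve \cite{Po}. When $k=2$, we write $w:=\det(X_1,X_2)$. This is a section of $\OO(a_1+a_2)=\OO(e_0-2)$, and it is nonzero with probability $1-o(1)$.

\begin{lemma}\label{sieve}
The proportion of $U\in W_g^k$ with $c_P(U)\geq1$ for some $P$ of degree greater than $y$ is $O(q^{-y})+o(1)$ as $g\to\infty$.
\end{lemma}

\begin{proof}
For $k=1$, sum $|P|^{-3}$ and add the contribution of $U=0$. For $k=2$, the places of degree at most $a_2$ contribute $O(q^{-y})$, by Lemma \ref{probabilities}(1). For the others, fix $X_1,X_2$ with $w\neq0$. At most one place $P$ of degree greater than $a_2$ divides $w$, and $X_2\not\equiv0\pmod P$. The condition $\det(X_0,X_2)\equiv0\pmod P$ then determines one entry of $X_0$ modulo $P$ in terms of the other. This has probability at most $q^{-a_2-1}$.
\end{proof}

\section{\bf Equidistribution of the solutions in residue classes}

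\subsection{\bf The statement of the problem.}
Fix integers $z,c\geq1$. Let $S$ be the set of places of degree at most $z$, let $M=\sum_{P\in S}P$, and let $m=\deg M$. Put $m_P=1$ for $P\in S$, and $m_P=0$ otherwise. We call $U\in W_g^k$ {\it good} if $c_P(U)\leq c$ for all $P\in S$ and $c_P(U)=0$ for all $P\notin S$.

Fix $f^0\in V_g$ and put $Z=U-\varphi_U(f^0)$. For good $U$, let $n(U)$ be the number of $f\equiv f^0\pmod{3M}$ with $\varphi_U(f)=U$. By Remark \ref{local}, it is the number of solutions $h\in H^0(\mathcal E(-M))$ of $\varphi_U(h)=Z$. Define
$$n^*(U):=\begin{cases}q^{(2-k)g+3+(k-3)m}\,|D(U)|&\text{if }Z\in\varphi_U(PO_P^3)\text{ for all }P\in S,\\0&\text{otherwise.}\end{cases}$$
There is no local obstruction at $P\notin S$, where $\varphi_U$ is surjective.

\begin{theorem}\label{equidistribution}
For fixed $z$ and $c$, and uniformly in $f^0$, we have
$$\sum_{U\ {\rm good}}\big(n(U)-n^*(U)\big)=o(q^{2g})\qquad(g\to\infty).$$
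\end{theorem}

\subsection{\bf The case $k=1$.}
For $g\geq3m$ we have $H^1(\KK)=0$, by Lemma \ref{kernel}(2). So the equation has a global solution whenever it has local ones, and it then has $q^{\chi(\KK)}$ solutions. Thus $n(U)=n^*(U)$ for every good $U$.

\subsection{\bf The case $k=2$.}
Now $\KK$ is a line bundle of bounded degree, and $H^1(\KK)$ need not vanish. Below, $\psi$ denotes the trace to $\F_3$ followed by a fixed nontrivial character of $\F_3$, on any finite field of characteristic $3$. The source of cancellation is the following lemma, whose proof is Kloosterman's fourth moment computation.

\begin{lemma}\label{kloosterman}
Let $F$ be a finite field of characteristic $3$, let $\beta\in F^\times$, and let $\mu:F\to F$ be any function. For $x,y\in F$, define
$$\Phi_{x,y}(v)=\psi\Big(\beta\,\frac{y+\mu(v)}{x+v}\Big)\quad(v\neq-x),\qquad\Phi_{x,y}(-x)=0.$$
Then
$$\Av_{x,y}\ \max_\eta\Big|\Av_v\Phi_{x,y}(v)\eta(v)\Big|\leq(3/|F|)^{1/4},$$
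where $\eta$ runs through the additive characters of $F$.
\end{lemma}

\begin{proof}
By H\"older's inequality, the fourth power of the left-hand side is at most
$$\Av_{x,y}\sum_\eta\Big|\Av_v\Phi_{x,y}(v)\eta(v)\Big|^4
=\Av_{x,y}\ \Av_{v_1+v_2=v_3+v_4}\Phi_{x,y}(v_1)\Phi_{x,y}(v_2)\overline{\Phi_{x,y}(v_3)\Phi_{x,y}(v_4)}.$$
Put $s_j=x+v_j$. The average over $y$ vanishes unless the $s_j$ are nonzero and $s_1^{-1}+s_2^{-1}=s_3^{-1}+s_4^{-1}$. As $s_1+s_2=s_3+s_4$, this forces $s_1+s_2=0$ or $\{s_1,s_2\}=\{s_3,s_4\}$. That leaves at most $3|F|^2$ of the $|F|^3$ quadruples.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equidistribution} for $k=2$]
Implied constants may now depend on $z$ and $c$. By \eqref{trivial}, both $n(U)$ and $n^*(U)$ are $O(1)$. There are $O(1)$ possibilities for $D(U)$, so we fix one of them, $D$, and sum over the $U$ with $D(U)=D$.

\medskip
\noindent{\bf Step 1. An exponential sum.} Assume that $w\neq0$, and let $L_P=X_1O_P+X_2O_P$. A solution $h$ is determined by $h_0$. A section $h_0$ of $\OO(e_0)$ comes from a solution if and only if it lies, for every $P$, in the set
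$$\Theta_P:=\{\theta\in P^{m_P}O_P\mid Z-\theta X_0\in P^{m_P}L_P\}.$$
The local kernel of $\varphi_U$ is generated by the vector of signed $2\times2$ minors of $X$, divided by the $c_P(U)$--th power of a uniformizer. Hence $\Theta_P$ is empty or a coset of $P^{n_P}O_P$, where
$$N=\sum_Pn_PP:=M+\operatorname{div}(w)-D,\qquad\deg N=e_0-2+m-\deg D .$$
All $\Theta_P$ are non-empty exactly when $n^*(U)\neq0$.

For $\xi\in H^0(\Omega(N)\otimes\OO(-e_0))$, put $\Psi_P(U)=\psi(\Res_P\xi\theta)$ for any $\theta\in\Theta_P$, and $\Psi_P(U)=0$ if $\Theta_P$ is empty. Serre duality and orthogonality of characters give
$$n(U)=q^{e_0+1-\deg N}\sum_\xi\prod_P\Psi_P(U).$$
The term $\xi=0$ equals $n^*(U)$. The line bundle $\Omega(N)\otimes\OO(-e_0)$ does not depend on $X_0$, and has degree $m-\deg D-4$. So there are $O(1)$ sections $\xi$, and a nonzero one does not vanish at any place of degree greater than $m$.

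\medskip
\noindent{\bf Step 2. The choice of a prime.} Let $y\geq m$. We call a place $\pp$ {\it useful} for $(X_1,X_2)$ if $\ord_\pp w=1$ and the left kernel of $(X_1,X_2)$ modulo $\pp$ is not a point of $\PP^1(\F_3)$. This is a condition modulo $\pp^2$, of probability
$$\frac{(|\pp|-3)(|\pp|^2-1)}{|\pp|^4}\Big(1-\frac1{|\pp|}\Big)\sim\frac1{|\pp|}.$$
For finitely many places, these conditions are independent once $g$ is large. Since $\sum1/|\pp|$ diverges, we can choose $y'$ such that, for large $g$, all but a proportion $1/y$ of the pairs $(X_1,X_2)$ have a useful place with $y<\deg\pp\leq y'$.

Fix such a pair, such a place $\pp$, and a nonzero $\xi$. Note that $w\neq0$ and $\pp\notin S$. Let $F$ be the residue field of $\pp$, and let $\lambda\in F^2$ span the left kernel. Because $\ord_\pp w=1$, we have $L_\pp=\{Y\in O_\pp^2\mid\lambda Y=0\text{ in }F\}$. We will show that, for large $g$,
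\begin{equation}\label{goal}
\Big|\Av_{X_0}\ \mathbf 1_{D(U)=D}\prod_P\Psi_P(U)\Big|\leq(3/|\pp|)^{1/4}.
\end{equation}

\medskip
\noindent{\bf Step 3. Shifting the column $X_0$.} Regard $\pp$ as a monic polynomial, and consider the group
$$H:=\Big\{\frac{b_1X_1+b_2X_2}{\pp}\ \Big|\ b_i\in\F_q[t],\ \deg b_i<\deg\pp,\ \ \pp\mid b_1X_1+b_2X_2\Big\}.$$
It has order $|\pp|$. Since $a_0\geq a_1,a_2$, it lies in $H^0(\OO(a_0))^2$, and its elements lie in $L_P$ for all $P\neq\pp$, including $P=\infty$. If $Y\in H$ and $\lambda Y=0$, then $Y\in L_\pp$; so $\pp$ divides $b_1$ and $b_2$, and $Y=0$. Hence $Y\mapsto\lambda Y$ is an isomorphism $H\simeq F$.

Replace $X_0$ by $X_0+Y$, with $Y\in H$, and let $P\neq\pp$. Locally at $P$ this is a column operation, so $c_P(U)$ does not change. The vector $Z$ changes by $\nu(Y):=Y^{(3)}-f^0_0Y$, which is additive in $Y$. For $\theta\in P^{m_P}O_P$ we have $\theta Y\in P^{m_P}L_P$. So the new set $\Theta_P$ is defined by
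$$Z+\nu(Y)-\theta X_0\in P^{m_P}L_P .$$
The pairs $(Y,\theta)$ satisfying this condition form a coset of a subgroup, or the empty set. Consequently, if $c_P(U)=\ord_PD$, then $\Psi_P$ is either zero as a function of $Y$, or is supported on a coset of a subgroup of $H$, on which it is a character times a constant of modulus $1$. Such a function is a linear combination of characters of $H$, with coefficients whose absolute values add up to at most $1$. This property is preserved by products. Therefore it holds, as a function of $Y$, for
$$\prod_{P\neq\pp}\mathbf 1_{c_P(U)=\ord_PD}\,\Psi_P(U).$$

\medskip
\noindent{\bf Step 4. The factor at $\pp$.} We have $c_\pp(U)=0$ if and only if $\lambda X_0\neq0$. In that case $\Theta_\pp$ is the residue class of
$$\frac{\lambda Z}{\lambda X_0}=\frac{\lambda X_0^{(3)}+\kappa}{\lambda X_0}-f_0^0,\qquad\kappa:=\lambda\big(tX_1^{(3)}+t^2X_2^{(3)}\big)\in F .$$
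By Step 1, $\xi$ has a simple pole at $\pp$, with some residue $\beta\neq0$. Put
$$x_1=\lambda X_0,\qquad x_2=\lambda X_0^{(3)}+\kappa,\qquad v=\lambda Y,\qquad\mu(v)=\lambda Y^{(3)}.$$
Up to a constant of modulus $1$, the value of $\mathbf 1_{c_\pp(U)=0}\Psi_\pp(U)$ at $X_0+Y$ is $\Phi_{x_1,x_2}(v)$, in the notation of Lemma \ref{kloosterman}.

The additive map $T\mapsto(\lambda T,\lambda T^{(3)})$ from $F^2$ to itself is injective. Indeed, $\lambda T=0$ means that $T=r(\lambda_2,-\lambda_1)^T$, and then $\lambda T^{(3)}=r^3(\lambda_1\lambda_2^3-\lambda_2\lambda_1^3)$. The second factor is nonzero because $\pp$ is useful. So $(x_1,x_2)$ is uniformly distributed in $F^2$ as soon as $a_0\geq y'$.

Now write the average in \eqref{goal} as an average over $X_0$ of an average over $X_0+H$. By Step 3, the inner average is bounded by the largest Fourier coefficient of $\Phi_{x_1,x_2}$. Lemma \ref{kloosterman} then gives \eqref{goal}.

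\medskip
Steps 1--4 show that the upper limit of $q^{-2g}\big|\sum(n(U)-n^*(U))\big|$ is $O(y^{-1}+q^{-y/4})$. Letting $y\to\infty$ completes the proof.
\end{proof}

\section{\bf Moments and divisibility of class numbers}

\subsection{\bf Local densities.}
For each place $P$, choose a non-empty set $\Sigma_P\subset O_P$ which is a union of classes modulo $P^3$, subject to the following conditions.
\begin{itemize}
\item For finite $P$, the set $\Sigma_P$ is contained in $\{f\mid\ord_Pf\leq1\}$, with equality for almost all $P$.
\item There are $j\in\{0,1,2\}$ and $a\in\F_q^\times$ such that $\Sigma_\infty=a\tau^j+\tau^{j+1}O_\infty$.
\end{itemize}
Let $\mathcal F_g$ be the set of $f\in V_g$ lying in all $\Sigma_P$. If no extra conditions are imposed at finite places, it is the set of squarefree polynomials of degree $2g+2-j$ with leading coefficient $a$. The elementary squarefree sieve gives
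\begin{equation}\label{count}
|\mathcal F_g|\sim q^{2g+3}\prod_P\vol(\Sigma_P),
\end{equation}
and the product is positive. Put $\delta_\infty=3$ if $j=2$ and $a$ is a square, and $\delta_\infty=1$ otherwise. Put $\delta_P=1$ for finite $P$.

For $U\in O_P^k$ with $c_P(U)<\infty$, define
$$\sigma_P(U):=|P|^{c_P(U)+k-3}\cdot\#\{f^0\in\Sigma_P\bmod P^3\mid U-\varphi_U(f^0)\in\varphi_U(PO_P^3)\}.$$

\begin{lemma}\label{density}
The function $\sigma_P(U)\mathbf 1_{c_P(U)\leq c}$ depends only on $X$ modulo $P^{c+1}$, and
$$\int_{O_P^k}\sigma_P(U)\,dU=\delta_P^k\vol(\Sigma_P).$$
\end{lemma}

\begin{proof}
For $i\geq1$, put
$$\sigma_{P,i}(U):=|P|^{ki}\vol\{f\in\Sigma_P\mid\varphi_U(f)\equiv U\bmod P^i\}.$$
If $i>c_P(U)$, then $\varphi_U(PO_P^3)$ contains $P^iO_P^k$ and has index $|P|^{c_P(U)+k}$ in $O_P^k$. So $\sigma_{P,i}(U)=\sigma_P(U)$, which gives the first assertion. In all cases $\sigma_{P,i}(U)\leq|P|^{c_P(U)}$, and this bound is integrable by Lemma \ref{probabilities}(1). By dominated convergence, it suffices to show that $\int\sigma_{P,i}=\delta_P^k\vol(\Sigma_P)$ for all $i\geq1$.

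Integrating over $U$ first, we get $\int\sigma_{P,i}=\int_{\Sigma_P}\Delta(f)^k\,df$, where $\Delta(f)$ is the order of the cokernel of the additive map
$$O_P\longrightarrow O_P/P^i,\qquad u\longmapsto\CC(uf)-u.$$
The characters of $O_P/P^i$ are $u\mapsto\psi(\Res_P uv\,d\tau)$, for $v\in P^{-i}O_P/O_P$. Since
$$\psi(\Res_P\CC(uf)v\,d\tau)=\psi(\Res_Pufv^3\,d\tau),$$
the number $\Delta(f)$ counts the $v$ with $fv^3-v\in O_P$. If such a $v$ has a pole of order $r\geq1$, then $\ord_Pf=2r$. For $f\in\Sigma_P$ this forces $P=\infty$, $j=2$ and $v=x/\tau$, with $ax^3=x$. Hence $\Delta(f)=\delta_P$.
\end{proof}

\subsection{\bf The first two moments.}

\begin{theorem}\label{main}
For $k\in\{1,2\}$ and every system $(\Sigma_P)_P$ as above,
$$\lim_{g\to\infty}\ \Av_{f\in\mathcal F_g}r_k(f)=\delta_\infty^k .$$
\end{theorem}

\begin{proof}
Take $z$ so large that $S$ contains all places with extra conditions, and take $c\geq z$. Let $\mathcal F_{g,S}$ be the set of $f\in V_g$ lying in $\Sigma_P$ for all $P\in S$. By Corollary \ref{squares}, replacing $\mathcal F_g$ by $\mathcal F_{g,S}$ changes $\sum r_k(f)$ by $O(q^{2g-z})$. By Lemma \ref{kernel}(1), $r_k(f)$ counts the $U$ of full rank with $\varphi_U(f)=U$. If such a $U$ is not good, then $\deg D(U)>z$. By Proposition \ref{tail}, these $U$ contribute at most $(\varepsilon(z)+o(1))q^{2g}$.

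For large $g$, every class modulo $3M$ has a representative $f^0\in V_g$. Apply Theorem \ref{equidistribution} to each class in $\prod_{P\in S}\Sigma_P$ and add. The contribution of the good $U$ is then
$$q^{2g+3}\Big(\Av_{U\in W_g^k}\mathbf 1_{U\ \rm good}\prod_{P\in S}\sigma_P(U)+o(1)\Big).$$
The product is bounded on the good $U$. By Lemma \ref{density}, the Chinese remainder theorem and Lemma \ref{sieve}, the average tends to
$$\prod_{P\in S}\int_{c_P(U)\leq c}\sigma_P(U)\,dU\ \cdot\prod_{P\notin S}\vol\{U\in O_P^k\mid c_P(U)=0\}.$$
The second product is $1+O(q^{-z})$, by Lemma \ref{probabilities}(1). As $c\to\infty$, the first tends to $\delta_\infty^k\prod_{P\in S}\vol(\Sigma_P)$, by Lemma \ref{density}. The errors in the first paragraph do not depend on $c$. So we may let $g$, then $c$, and then $z$ tend to infinity, and conclude by \eqref{count}.
\end{proof}

\begin{theorem}\label{moments}
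Let $q$ be a power of $3$ and $a\in\F_q^\times$. Let $f$ run through the squarefree polynomials of degree $n$ with leading coefficient $a$, where $n\to\infty$ with fixed parity.
\begin{enumerate}
\item If $n$ is odd or $a$ is not a square, then $\Av|\Cl(f)[3]|\to2$ and $\Av|\Cl(f)[3]|^2\to6$.
\item If $n$ is even and $a$ is a square, then $\Av|\Cl(f)[3]|\to4/3$ and $\Av|\Cl(f)[3]|^2\to22/9$.
\item In all cases, the Jacobian $J$ of $y^2=f$ satisfies $\Av|J(\F_q)[3]|\to2$ and $\Av|J(\F_q)[3]|^2\to6$.
\end{enumerate}
The limits are unchanged if $f$ is restricted to given classes modulo $P^3$, not divisible by $P^2$, for finitely many primes $P$.
\end{theorem}

\begin{proof}
By Theorem \ref{main} and \eqref{rk}, the first two moments of $|\Lambda_g(f)|$ tend to $1+\delta_\infty$ and $1+4\delta_\infty+\delta_\infty^2$. These are $2$ and $6$ for $\delta_\infty=1$, and $4$ and $22$ for $\delta_\infty=3$. Now apply Proposition \ref{classgroup}, with $j\in\{1,2\}$ for parts (1) and (2), and with $j\in\{0,1\}$ for part (3).
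\end{proof}

\subsection{\bf Class numbers divisible by $3$.}

\begin{theorem}\label{divisibility}
In the families of Theorem \ref{moments}, the following hold.
\begin{enumerate}
\item In the imaginary case, the lower and upper densities of the $f$ with $3\mid\#\Cl(f)$ lie in $[7/16,\,1/2]$. The $f$ for which $\Cl(f)$ has $3$--rank exactly $1$ have lower density at least $5/12$.
\item In the real case, the corresponding interval is $[23/144,\,1/6]$, and the corresponding lower bound is $17/108$.
\item In all cases, the bounds of part (1) hold for $J(\F_q)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Y\in\{1,3,9,\dots\}$ be the order of the $3$--torsion subgroup, and put $s_1=Y-1$ and $s_2=(Y-1)(Y-3)$. Checking the cases $Y=1,3,9$ and $Y\geq27$ gives
$$\frac{8s_1-s_2}{16}\leq\mathbf 1_{Y>1}\leq\frac{s_1}2,\qquad\frac{6s_1-s_2}{12}\leq\mathbf 1_{Y=3}.$$
By Theorem \ref{moments}, the means of $s_1$ and $s_2$ tend to $1$ and $1$ in cases (1) and (3), and to $1/3$ and $1/9$ in case (2). Averaging the inequalities gives the result.
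\end{proof}

\begin{remark}\rm
The Cohen--Lenstra conjectures predict that the density of class numbers divisible by $3$ is $1-\prod_{i\geq1}(1-3^{-i})=0.43987\ldots$ in the imaginary case, and $1-\prod_{i\geq2}(1-3^{-i})=0.15981\ldots$ in the real case. The lower bounds proved above are $0.4375$ and $0.15972\ldots$.
\end{remark}

\end{document}
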